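\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title[Sharp reversed Strichartz estimates]{The sharp range of reversed Strichartz estimates in $\R^{3+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

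\begin{abstract}
We determine, up to its boundary, the range of the reversed Strichartz estimates in $L^q_xL^p_t$, $p\ge2$, with the natural low-frequency scaling, for the Klein--Gordon and Schr\"odinger equations in $\R^{3+1}$. It is given by $q>30/11$ and $4/q+1/p<3/2$. In particular, the Schr\"odinger maximal estimate in $L^q(\R^3)$ holds for all finite $q>30/11$, which matches the counterexample of Du, Kim, Wang and Zhang. The proof combines polynomial partitioning with a decoupling argument whose exponent changes with the frequency scale. We also extend the estimates to equations with a potential.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The linear Klein--Gordon equation}
This paper concerns the decay of solutions to
\begin{equation}\label{kg}
u_{tt}-\Delta u+u+Vu=0,\qquad (x,t)\in\R^{3+1},
\end{equation}
in the reversed Strichartz norms $L^q_xL^p_t$, in which one integrates in time first. These norms are well suited to time-independent potentials. They were studied by Beceanu--Goldberg \cite{BeGo} for the wave equation and by Beceanu--Chen \cite{BeCh} for \eqref{kg}. The latter authors place the dispersive part of a finite energy solution in
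$$
L^\infty_xL^2_t\cap L^{12,2}_xL^2_t\cap L^{6,2}_xL^\infty_t\cap L^{24/5,2}_xL^{8,2}_t,
$$
and use this to solve the quintic equation for small data.

A smaller $q$ means stronger spatial decay. The method of \cite{BeCh} bounds the fundamental solution in absolute value and stops at $q=24/5$. We ask how small $q$ can be.

\subsection{The free equation}
At frequency $\kappa\le1$, the free Klein--Gordon flow is a rescaling of the operator
\begin{equation}\label{E}
E_\kappa f(x,t)=\int_{\R^3}e^{i(x\cdot\xi+t\phi_\kappa(\xi))}f(\xi)\,d\xi,\qquad
\phi_\kappa(\xi)=\frac{|\xi|^2}{1+\sqrt{1+\kappa^2|\xi|^2}}.
\end{equation}
The limit $\kappa=0$ is the Schr\"odinger flow. Accordingly, the natural regularity at low frequencies is
$$
\gamma=\frac32-\frac3q-\frac2p,
$$
and the question contains the $L^q$ problem for the Schr\"odinger maximal function, which is the case $p=\infty$.

Two obstructions are known. A single wave packet forces $4/q+1/p\le3/2$. An arithmetic example of Du--Kim--Wang--Zhang \cite{DKWZ}, built on that of Bourgain \cite{Bou}, forces $q\ge30/11$. We show that, up to the boundary, there are no others.

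\subsection{Main results}
Call $(q,p)$ \emph{admissible} if
\begin{equation}\label{adm}
\frac{30}{11}<q<\infty,\qquad 2\le p\le\infty,\qquad \frac4q+\frac1p<\frac32 .
\end{equation}

\begin{theorem}[Reversed Strichartz estimates, see Section \ref{sec:free}]\label{main}
If $(q,p)$ is admissible, then
\begin{align}
\|e^{it\Delta}f\|_{L^{q,2}_xL^p_t}&\les\|f\|_{\dot H^\gamma},\label{mainS}\\
\|e^{it\sqrt{-\Delta+1}}f\|_{L^{q,2}_xL^p_t}&\les\|f\|_{\dot H^\gamma}+\|f\|_{\dot H^2}.\label{mainKG}
\end{align}
If $q,p\ge2$ and either $q<30/11$ or $4/q+1/p>3/2$, then both estimates fail, even with $L^q_x$ in place of $L^{q,2}_x$.
\end{theorem}

Since $L^{q,2}\subset L^q$, the choice $p=\infty$ gives the following. The local statement comes from H\"older's inequality.

\begin{corollary}[Maximal estimate]\label{max}
The estimate
$$
\Big\|\sup_{t\in\R}|e^{it\Delta}f|\Big\|_{L^q(\R^3)}\les\|f\|_{\dot H^{3/2-3/q}}
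$$
holds for $30/11<q<\infty$ and fails for $2\le q<30/11$. The maximal function is also bounded from $H^s(\R^3)$ to $L^{30/11}(B(0,1))$ for every $s>2/5$.
\end{corollary}

For the perturbed equation, let $H=-\Delta+V$ and let $P_c$ be the projection on its continuous spectrum.

\begin{theorem}[see Section \ref{sec:pot}]\label{pot}
Let $V$ be real, with $\langle x\rangle^\beta V\in L^2(\R^3)$ for some $\beta>1$. Suppose that zero is neither an eigenvalue nor a resonance of $H$. If $(q,p)$ is admissible, then
\begin{align*}
\|e^{-itH}P_cf\|_{L^{q,2}_xL^p_t}&\les\|H^{\gamma/2}P_cf\|_{2},\\
\|e^{it\sqrt{H+1}}P_cf\|_{L^{q,2}_xL^p_t}&\les\|H^{\gamma/2}P_cf\|_{2}+\|HP_cf\|_2 .
\end{align*}
\end{theorem}

All these results follow from one weighted inequality. A \emph{weight} is a nonnegative, bounded, compactly supported measurable function $w$ on $\R^4$. We set
$$
[w]=\sup_{z\in\R^4,\ r>0}r^{-3}\int_{B(z,r)}w .
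$$

\begin{theorem}[Weighted estimate, see Section \ref{sec:top}]\label{weighted}
Let $\eps>0$, $R\ge1$ and $0\le\kappa\le1$. If $f$ is supported in $B(0,2)$ and $w$ is supported in a ball of radius $R$, then
$$
\int|E_\kappa f|^2w\le C_\eps R^\eps\,\|w\|_1^{4/15}\,[w]^{2/3}\,\|w\|_\infty^{1/15}\,\|f\|_2^2 .
$$
\end{theorem}

\subsection{Discussion of the results}

\textbf{Earlier work.} In one dimension, reversed estimates for the Schr\"odinger flow go back to Kenig--Ponce--Vega \cite{KPV}. Lee--Rogers--Vargas \cite{LRV} treated higher dimensions by bilinear restriction, which in $\R^3$ requires $q>3$. Planchon's conjecture, discussed there, predicted the maximal estimate for $q>8/3$. It was disproved in \cite{DKWZ}.

In the plane, the sharp maximal estimate is due to Du--Guth--Li \cite{DGL}. The sharp local $L^2$ estimate in higher dimensions is due to Du--Zhang \cite{DuZh}. Partial $L^q$ results in dimensions three and higher were obtained by Wu \cite{Wu}, Cao--Miao--Wang \cite{CMW} and Du--Li \cite{DuLi}. Lin \cite{Lin} recently obtained further ranges of mixed norms. To our knowledge, none of these works reaches $30/11$, and Corollary \ref{max} is the first determination of the threshold in a dimension higher than two.

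\textbf{The method.} As in \cite{DGL}, polynomial partitioning reduces matters to waves that travel tangentially to an algebraic hypersurface. For such waves, and for $[w],\|w\|_\infty\le1$, we prove two bounds, up to factors $R^\eps$:
\begin{equation}\label{two}
R^{-1/6}\|w\|_1^{1/3}\qquad\text{and}\qquad R^{1/4}\|w\|_1^{1/6}.
\end{equation}
They agree when $\|w\|_1=R^{5/2}$, which is the size of the example in \cite{DKWZ}. Their geometric mean with exponents $3/5$ and $2/5$ is $\|w\|_1^{4/15}$.

The first bound comes from a second partitioning, together with a version of the transverse equidistribution of Guth \cite{Gu3}. It is close to arguments in \cite{DGL,DGLZ,DuLi}.

The second bound is the main new ingredient. The trilinear Kakeya inequality loses a power of $\sigma$ when the velocities through a point lie in a strip of width $\sigma$. In that case we decouple in $L^6$ down to frequency scale $\sigma$, and in $L^4$ below it. The resulting gain cancels the loss exactly. This argument draws on the broad--narrow method of Bourgain--Guth \cite{BoGu}, on refined Strichartz and decoupling estimates \cite{DGL,DGLZ,GIOW}, and on their weighted form in Carbery--Iliopoulou--Wang \cite{CIW}.

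\textbf{What remains open.} We do not treat the boundary of \eqref{adm}, nor the optimal local regularity for $2<q<30/11$. The two derivatives used at high frequencies in \eqref{mainKG} are not optimal. The failure of \eqref{mainKG} for $q<30/11$ is a low-frequency phenomenon, and we do not claim it for Klein--Gordon data of one fixed frequency.

\subsection{Notations}
We write $z=(x,t)$, $E=E_\kappa$ and $\phi=\phi_\kappa$. All constants are uniform in $\kappa\in[0,1]$. Implicit constants may depend on the small parameters $\eps,\delta,\eta$ and on degrees of polynomials. Constants $C$ that appear in exponents are absolute. For a box $P$, its concentric dilate by the factor $a$ is $aP$. A $j$-plane is an affine subspace of $\R^3$ of dimension $j$.

\subsection{Organization}
Section \ref{sec:wp} introduces wave packets. Section \ref{sec:flat} contains the decoupling argument. In Section \ref{sec:poly} we carry out the two partitionings and prove Theorem \ref{weighted}. Theorems \ref{main} and \ref{pot} are deduced in Section \ref{sec:rev}. Appendix \ref{app:tools} states the theorems from harmonic analysis that we quote, and Appendix \ref{app:dist} treats distance functions of algebraic sets.

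\section{Wave packets for the free flow}\label{sec:wp}

On bounded sets, the Hessian of $\phi$ is comparable to the identity. The velocity at frequency $\xi$ is
\begin{equation}\label{vel}
v(\xi)=-\nabla\phi(\xi)=-\frac{\xi}{1+\kappa^2\phi(\xi)},\qquad\text{and}\qquad |v|\le3,\quad\kappa|v|\le\frac3{\sqrt{10}}\quad\text{for }|\xi|\le3 .
\end{equation}

Fix a real $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{k\in\Z^3}\chi(\xi-k)^2=1$. Let $R$ be large and let $z_0=(x_0,t_0)$. For $T=(\xi_T,y_T)\in R^{-1/2}\Z^3\times R^{1/2}\Z^3$, set
$$
f_T(\xi)=(2\pi)^{-3/2}R^{3/4}\chi\big(R^{1/2}(\xi-\xi_T)\big)e^{-i(x_0+y_T)\cdot\xi-it_0\phi(\xi)} .
$$
By Fourier series, the $f_T$ form a Parseval frame of $L^2(\R^3)$. Put
$$
v_T=v(\xi_T),\quad \bv_T=(v_T,1),\quad x_T(t)=x_0+y_T+(t-t_0)v_T,\quad r_T(z)=|x-x_T(t)| .
$$
Integration by parts gives, for every $N$,
\begin{equation}\label{decay}
|Ef_T(z)|\le C_NR^{-3/4}\big(1+R^{-1/2}r_T(z)\big)^{-N},\qquad|t-t_0|\le20R .
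\end{equation}

A \emph{wave at scale $R$} with center $z_0$ is a sum $u=\sum_Tc_TEf_T$ over indices with $|\xi_T|\le2+R^{-1/4}$, considered together with its coefficients. Its \emph{tubes} are the $T$ with $c_T\neq0$, and $\|u\|^2=\sum|c_T|^2$. Note that $\|u\|_\infty\les\|u\|$. A \emph{subwave} is the sum over a subset of the tubes. If $f$ is supported in $B(0,2)$, then $Ef$ is a wave with $\|Ef\|=\|f\|_2$.

Throughout,
$$
0<\delta\le\eta\le\tfrac1{100},\qquad W=R^{1/2+\delta},\qquad\rho=R^{1-\eta}.
$$
We say that $T$ \emph{passes through} $z$ if $r_T(z)\le W$. By \eqref{decay}, the tubes with $r_T(z)\ge W/8$ contribute $O(R^{-N})\|u\|$ to $u(z)$, for every $N$. We call such terms negligible and omit them. In our estimates they produce errors $O(R^{-N})\|w\|_1\|u\|^2$. These are harmless because a weight supported in a ball of radius $R$ satisfies
\begin{equation}\label{triv}
\|w\|_1\les R^3[w],\qquad\|w\|_1\les R^4\|w\|_\infty .
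\end{equation}

\begin{lemma}\label{rescale}
Let $u$ be a wave at scale $R$ and let $z'\in B(z_0,R)$. Up to a negligible error, $u$ equals a wave $u'$ at scale $\rho$ with center $z'$, such that $\|u'\|\le\|u\|$. For each tube $T'$ of $u'$ there is a tube $T$ of $u$ with
$$
|v_T-v_{T'}|\les\rho^{-1/2},\qquad|x_T(t)-x_{T'}(t)|\le2W\quad\text{for }|t-t'|\le10\rho .
$$
\end{lemma}

\begin{proof}
Expand $\sum c_Tf_T$ in the frame at scale $\rho$. The product $\langle f_T,f_{T'}\rangle$ vanishes unless $|\xi_T-\xi_{T'}|\les\rho^{-1/2}$. By integration by parts, it decays rapidly in $R^{-1/2}|x_T(t')-x_{T'}(t')|$. Keep only those $T'$ for which some tube $T$ of $u$ satisfies this frequency condition and $|x_T(t')-x_{T'}(t')|\le W$. By Schur's test, the other coefficients are negligible in $\ell^2$. Finally, $R^{-1/4}+C\rho^{-1/2}\le\rho^{-1/4}$ for large $R$.
\end{proof}

\section{Waves with locally flat velocities}\label{sec:flat}

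This section is devoted to the following estimates.

\begin{proposition}\label{flat}
Let $k\in\{2,3\}$. Let $u$ be a wave at scale $R$ with $\|u\|=1$, and let $w$ be supported in $B(z_0,R)$. Suppose that, whenever $w(z)>0$, the velocities of the tubes of $u$ passing through $z$ lie within $R^{-1/2+\eta}$ of a $(k-1)$-plane, which may depend on $z$. Then
\begin{align}
\int|u|^2w&\les R^{-1/6+C\eta}\,\|w\|_1^{1/3}[w]^{2/3}&&\text{if }k=2,\label{flat2}\\
\int|u|^2w&\les R^{1/4+C\eta}\,\|w\|_1^{1/6}[w]^{2/3}\|w\|_\infty^{1/6}&&\text{if }k=3.\label{flat3}
\end{align}
\end{proposition}

\subsection{Caps, blocks and cells}
Let $K$ be the power of two in $[R^\eta,2R^\eta)$. Put $\Lambda=K^\eta$ and $\sigma_i=K^{-i}$. Let $n\le1/\eta$ be the largest integer with $\sigma_n\ge K^5R^{-1/2}$.

A \emph{cap} of generation $i$, $1\le i\le n$, is a dyadic cube $\tau\subset\R^3$ of side $\sigma_i$ that meets $B(0,3)$. Its \emph{children} are the caps of generation $i+1$ inside it. Let $u_\tau$ be the subwave with $\xi_T\in\tau$, and let $v_\tau$ be the velocity at the center of $\tau$. Define
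$$
\tau^*=\big\{(x,t):|x-tv_\tau|_\infty\le\sigma_i^{-1},\ |t|\le\sigma_i^{-2}\big\},\qquad
\A_\tau h(z)=\frac1{|K^3\tau^*|}\int_{z+K^3\tau^*}h .
$$
For a child $\tau'$ of $\tau$,
\begin{equation}\label{nest}
K\tau^*\subset C\tau'^*,\qquad\tau'^*\subset CK^2\tau^* .
\end{equation}
Covering $K^3\tau^*$ by $O(\sigma_i^{-1})$ balls of radius $K^3\sigma_i^{-1}$, we get
\begin{equation}\label{avg}
\A_\tau w\les[w]\,\sigma_i .
\end{equation}
The space-time spectrum of $u_\tau$ lies in a box dual to $\tau^*$. Hence, up to a negligible error,
\begin{equation}\label{const}
|u_\tau(z)|^2\les|\tau^*|^{-1}\int_{z+\Lambda^{1/2}\tau^*}|u_\tau|^2 .
\end{equation}

Let $\lambda_\tau$ be the power of two in $[\sigma_iR^{1/2},2\sigma_iR^{1/2})$. Thus $\lambda_\tau\ge K^5$, and $\lambda_\tau\ge K^6$ if $i<n$. Tile $\R^4$ by translates $\Pi$ of $\lambda_\tau\tau^*$, called the \emph{blocks} of $\tau$. Cut each block into translates $P$ of $K^2\tau^*$, called \emph{cells}.

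If $\xi_T\in\tau$, then $r_T$ varies by $O(R^{1/2})$ on $3\Pi$. We say that such a tube is \emph{near} $\Pi$ if $r_T\le W/2$ at the center of $\Pi$. A tube near $\Pi$ passes through every point of $3\Pi$. Conversely, if $\xi_T\in\tau$ and $r_T\le W/4$ somewhere on $3\Pi$, then $T$ is near $\Pi$.

\subsection{Narrow and broad children}
Fix $j\in\{0,1,2\}$, a cap $\tau$ of generation $i\le n-2$, and a block $\Pi$ of $\tau$. Give each child $\tau'$ the mass $\sum|c_T|^2$, summed over its tubes near $\Pi$. Fix $C_0$ such that $|v_T-v_{\tau'}|\le(C_0-1)\sigma_{i+1}$ whenever $\xi_T\in\tau'$.

Suppose that, for some $j$-plane $L$, the children with $\dist(v_{\tau'},L)\le C_0\sigma_{i+1}$ carry more than half of the mass. Remove them and call them a \emph{narrow group}. Repeat this with the remaining children and the remaining mass, at most $(\log R)^2$ times.

If the limit on the number of steps is reached, or if the remaining mass is zero, then the sum of the remaining $u_{\tau'}$ is negligible on $\Pi$, and we discard these children. Otherwise we call them \emph{$j$-broad in $\Pi$}. In this case let $\nu_\Pi$ be the measure that places mass $|c_T|^2$ at $v_T$, for each of their tubes near $\Pi$. Then $\nu_\Pi\ne0$, and
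\begin{equation}\label{broad}
\nu_\Pi\big(\{v:\dist(v,L)\le\sigma_{i+1}\}\big)\le\tfrac12\nu_\Pi(\R^3)\qquad\text{for every $j$-plane }L .
\end{equation}

For a cap $\tau'$ of generation $2,\dots,n-1$, define
$$
G_j(\tau')=\bigcup2\Pi,\qquad G_j^+(\tau')=\bigcup3\Pi,
$$
with unions over the blocks $\Pi$ of its parent in which $\tau'$ is $j$-broad. In generation $1$, let both sets be empty. In generation $n$, let both be $\R^4$, and regard every cap as $j$-broad in every block of its parent.

\subsection{Decoupling until the first broad step}

\begin{lemma}\label{stage}
Let $j\in\{0,1,2\}$ and $s=1+j/2$. Let $\tau_0$ be a cap and let $h$ be a weight supported in $B(z_0,2R)$. Then, up to an error $O(R^{-N})\|h\|_s$,
$$
\int|u_{\tau_0}|^2h\les K^C\sum_{\tau\subseteq\tau_0}\int|u_\tau|^2\,\one_{G_j(\tau)}\,(\A_\tau h^s)^{1/s},
$$
where the sum is over the caps of all generations.
\end{lemma}

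\begin{proof}
If $\tau_0$ has generation $n$, use \eqref{const} and Jensen's inequality. Otherwise let $i_0<n$ be its generation. Starting from $h_{\tau_0}=h$, we construct weights $h_\tau$ for the caps $\tau\subseteq\tau_0$. They vanish in generation $n$, and in generation $i<n$ they satisfy
\begin{gather}
\int_{z+K^2\tau^*}h_\tau^s\les\Lambda^{C(i-i_0)}\int_{z+2K^2\tau^*}h^s\qquad\text{for all }z,\label{inv}\\
\int|u_\tau|^2h_\tau\les\Lambda^C\sum_{\tau'}\int|u_{\tau'}|^2h_{\tau'}+K^C\sum_{\tau'}\int|u_{\tau'}|^2\,\one_{G_j(\tau')}(\A_{\tau'}h^s)^{1/s}.\label{step}
\end{gather}
Here $\tau'$ runs over the children of $\tau$. Since $\Lambda^n\le K$, iterating \eqref{step} proves the lemma.

Suppose that $h_\tau$ is given. On each cell $P\subset\Pi$, split $u_\tau$ into the narrow groups and the broad children of $\Pi$. This costs a factor $O((\log R)^2)\les\Lambda$.

\smallskip\noindent\textbf{I. Narrow groups.}
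Let $g$ be a narrow group. Suppose first that $j\ge1$, and let $p=2(j+2)/j$, so that $s$ is the exponent dual to $p/2$. H\"older's inequality and Lemma \ref{narrow} give
$$
\int_P\Big|\sum_{\tau'\in g}u_{\tau'}\Big|^2h_\tau\les\Lambda\|h_\tau\|_{L^s(P)}\sum_{\tau'\in g}\|u_{\tau'}\|^2_{L^p(\Lambda P)}
=\Lambda\sum_{\tau'\in g}\int|u_{\tau'}|^2h_{\tau',P}.
$$
Here $h_{\tau',P}$ is the multiple of $|u_{\tau'}|^{p-2}\one_{\Lambda P}$ whose $L^s$ norm is $\|h_\tau\|_{L^s(P)}$, or zero if $u_{\tau'}=0$. If $j=0$, then $g$ has $O(1)$ elements, and the same bound holds with $h_{\tau',P}=h_\tau\one_P$.

Set $h_{\tau'}=\sum_Ph_{\tau',P}$, summed over the cells on which $\tau'$ lies in a narrow group. The boxes $\Lambda P$ have overlap $O(\Lambda^4)$. If $\Lambda P$ meets $z+K^2\tau'^*$, then $2P\subset z+2K^2\tau'^*$ by \eqref{nest}. Hence \eqref{inv} for $\tau$ implies \eqref{inv} for $\tau'$.

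\smallskip\noindent\textbf{II. Broad children.}
There are at most $K^3$ of them, so we separate them by Cauchy--Schwarz. By \eqref{nest}, \eqref{const} and Jensen's inequality,
$$
\int_P|u_{\tau'}|^2h_\tau\les K^C\Big(\frac1{|P|}\int_Ph_\tau^s\Big)^{1/s}\int_{\Lambda P}|u_{\tau'}|^2 .
$$
For $z\in\Lambda P$ we have $z\in G_j(\tau')$ and $2P\subset z+K^3\tau'^*$. So, by \eqref{inv}, the factor in front of the last integral is $\les K^C(\A_{\tau'}h^s)^{1/s}(z)$. Summing over $P$ gives \eqref{step}.
\end{proof}

\subsection{The Kakeya bound}
Let $\mu_z$ be the measure that places mass $|c_T|^2$ at $v_T$, for each tube passing through $z$. Let $\tau_i(T)$ be the cap of generation $i$ containing $\xi_T$. For $2\le i\le n$, define
$$
M_{i,j}(z)=\sum\big\{|c_T|^2:\ r_T(z)\le W/4,\ z\in G_j^+(\tau_i(T))\big\}.
$$

\begin{lemma}\label{kak}
For all generations $2\le i,i'\le n$,
\begin{align*}
\sigma_i^{1/2}\int w\,M_{i,0}&\les K^C\big([w]R^{3/2}\big)^{1/2}\|w\|_1^{1/2},\\
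(\sigma_i\sigma_{i'})^{1/3}\int w\,\min(M_{i,0},M_{i',1})&\les K^C\big([w]R^{3/2}\big)^{2/3}\|w\|_1^{1/3}.
\end{align*}
\end{lemma}

\begin{proof}
We claim that, for every $j$-plane $L$,
\begin{equation}\label{spread}
\int\big(\dist(v,L)+R^{-1/2}\big)\,d\mu_z(v)\ges K^{-6}\sigma_iM_{i,j}(z).
\end{equation}
For $i=n$ this is clear, because $\sigma_n\le K^6R^{-1/2}$. For $i<n$, let $\nu$ be the sum of the measures $\nu_\Pi$ over the caps of generation $i-1$ and their blocks with $z\in3\Pi$. Then $M_{i,j}(z)\le\nu(\R^3)$ and $\nu\les\mu_z$. So \eqref{broad} implies \eqref{spread}.

Let $L_{12}$ be a line through $v_1$ and $v_2$. Define
\begin{align*}
\Phi_2(z)&=\iint\big(|v_1-v_2|+R^{-1/2}\big)\,d\mu_z\,d\mu_z,\\
\Phi_3(z)&=\iiint\big(|v_1-v_2|+R^{-1/2}\big)\big(\dist(v_3,L_{12})+R^{-1/2}\big)\,d\mu_z\,d\mu_z\,d\mu_z .
\end{align*}
Apply \eqref{spread} with $j=1$ in the variable $v_3$ and with $j=0$ in the variable $v_2$. Since $M_{i,j}(z)\le\mu_z(\R^3)$, this gives
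\begin{equation}\label{lower}
\sigma_iM_{i,0}^2\les K^{6}\Phi_2,\qquad\sigma_i\sigma_{i'}\min(M_{i,0},M_{i',1})^3\les K^{12}\Phi_3 .
\end{equation}

For $m=1,2,3$, let
$$
S_m(z)=\sum|c_{T_1}|^2\cdots|c_{T_m}|^2\,|\bv_{T_1}\wedge\dots\wedge\bv_{T_m}|,
$$
summed over tubes passing through $z$. Then $S_1\les1$ and
$$
\Phi_2\les S_2+R^{-1/2}S_1^2,\qquad\Phi_3\les S_3+R^{-1/2}S_1S_2+R^{-1}S_1^3 .
$$
Let $Q$ run over the cubes of a grid of side $W$ that meet $B(z_0,R)$. Each tube meets $O(R/W)$ of them. Using this and Theorem \ref{CV}, for tubes of radius $CW$, we get
$$
\sum_Q\sup_QS_1\les R^{1/2},\qquad\sum_Q\sup_QS_2\les1,\qquad\sum_Q\sup_QS_3^{1/2}\les1 .
$$
By Cauchy--Schwarz, $\sum_Q\sup_Q\Phi_m^{1/(m-1)}\les1$ for $m=2,3$. Since $\int_Qw\les[w]W^3$, H\"older's inequality yields
$$
\int w\,\Phi_m^{1/m}\les\Big(\sum_Q\Big(\int_Qw\Big)^m\Big)^{1/m}\les\big([w]W^3\big)^{(m-1)/m}\|w\|_1^{1/m}.
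$$
Together with \eqref{lower}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
Split $u$ into caps of generation $1$, at a cost $O(K^3)$. Then apply Lemma \ref{stage} successively with $j=0,\dots,k-1$. This gives
\begin{equation}\label{chain}
\int|u|^2w\les K^C\sum_{\tau_1\supseteq\dots\supseteq\tau_k}\int|u_{\tau_k}|^2h_k ,
\end{equation}
where
$$
h_1=\one_{G_0(\tau_1)}\A_{\tau_1}w,\qquad
h_2=\one_{G_1(\tau_2)}\big(\A_{\tau_2}h_1^{3/2}\big)^{2/3},\qquad
h_3=\one_{G_2(\tau_3)}\big(\A_{\tau_3}h_2^2\big)^{1/2}.
$$
These weights are supported in $B(z_0,2R)$ and bounded by $\|w\|_1$, so the errors from Lemma \ref{stage} are negligible.

Only caps $\tau_k$ of generation $n$ contribute. Indeed, suppose that $\tau_k$ has generation $i<n$ and $h_k\not\equiv0$. By \eqref{nest}, there is a block $\Pi$ in which $\tau_k$ is $(k-1)$-broad and such that $3\Pi$ contains a point $z$ with $w(z)>0$. All tubes near $\Pi$ pass through $z$. By hypothesis, $\nu_\Pi$ is then supported within $R^{-1/2+\eta}\le\sigma_i$ of a $(k-1)$-plane. This contradicts \eqref{broad}.

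At the cost of a constant, fix the generations $i_1,\dots,i_{k-1}$ of the other caps. Each tube now determines one chain of caps, and hence one weight $h_k=h_{k,T}$. Let
$$
\widetilde T=\{z:r_T(z)\le W/8,\ |t-t_0|\le2R\},\qquad|\widetilde T|\les K^3R^{5/2}.
$$
At any point, only $O(K^C)$ tubes of a cap of generation $n$ matter. So \eqref{decay} gives
$$
|u_{\tau_k}|^2\les K^CR^{-3/2}\sum_{\xi_T\in\tau_k}|c_T|^2\one_{\widetilde T}.
$$
Put $s=(k+1)/2$. By H\"older's inequality and $\sum|c_T|^2=1$, the part of \eqref{chain} with these generations is
\begin{equation}\label{holder}
\les K^CR^{1-\frac5{2s}}I^{1/s},\qquad I=\sum_T|c_T|^2\int_{\widetilde T}h_{k,T}^s .
\end{equation}
By \eqref{avg}, we have $h_1\les B_1:=\min(\|w\|_\infty,[w]\sigma_{i_1})$.

\smallskip\noindent\textbf{I. Case $k=2$.}
Here
$$
h_2^{3/2}\les B_1^{1/2}\A_{\tau_2}\big(\one_{G_0(\tau_1)}\A_{\tau_1}w\big).
$$
Move the averages onto the indicator functions. This enlarges $\widetilde T$ at most to $\{r_T\le W/4\}$, and $G_0(\tau_1)$ at most to $G_0^+(\tau_1)$. By Lemma \ref{kak},
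$$
I\les([w]\sigma_{i_1})^{1/2}\int w\,M_{i_1,0}\les K^C[w]\,R^{3/4}\|w\|_1^{1/2}.
$$
Inserting this in \eqref{holder} with $s=3/2$ gives \eqref{flat2}.

\smallskip\noindent\textbf{II. Case $k=3$.}
The averages commute, so $\A_{\tau_2}h_1\le\A_{\tau_1}\A_{\tau_2}w\les[w]\sigma_{i_2}$. Therefore
$$
h_2^2\les\one_{G_1(\tau_2)}B_1^{2/3}(\A_{\tau_2}h_1)^{4/3}
\les\|w\|_\infty^{1/3}[w]^{2/3}(\sigma_{i_1}\sigma_{i_2})^{1/3}\,\one_{G_1(\tau_2)}\A_{\tau_2}h_1 .
$$
The factor $(\sigma_{i_1}\sigma_{i_2})^{1/3}$ is exactly the one needed in Lemma \ref{kak}. Moving the averages as before, we obtain
$$
I\les\|w\|_\infty^{1/3}[w]^{2/3}(\sigma_{i_1}\sigma_{i_2})^{1/3}\int w\,\min(M_{i_1,0},M_{i_2,1})
\les K^C\|w\|_\infty^{1/3}[w]^{4/3}R\,\|w\|_1^{1/3}.
$$
Inserting this in \eqref{holder} with $s=2$ gives \eqref{flat3}.\qed

\section{Polynomial partitioning}\label{sec:poly}

A \emph{distance function of degree $D$} is a function $d(z)=\dist(z,Z)$, where $Z\ne\emptyset$ is the zero set of a nonzero polynomial on $\R^4$ of degree at most $D$. Outside a null set it is $C^1$ with $|\nabla d|=1$. We denote the open set where this holds by $\Omega_d$; see Appendix \ref{app:dist}.

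A wave at scale $R$ is \emph{$\delta$-tangent to $d$} if each of its tubes satisfies
\begin{equation}\label{tangent}
|\bv_T\cdot\nabla d(z)|\le W/R\qquad\text{for }z\in\Omega_d,\quad r_T(z)\le10W,\quad|t-t_0|\le10R .
\end{equation}
Thus the wave is tangent to all the nearby level sets of $d$.

\subsection{One partitioning step}

\begin{lemma}\label{part}
Let $u$ be a wave at scale $R$, let $w\neq0$ be supported in $B(z_0,R)$, let $D$ be large, and let $m\in\{3,4\}$. If $m=3$, fix one of the four coordinates. There are a distance function $d$ of degree $D$, independent of that coordinate if $m=3$, and subwaves of $u$ such that
$$
\int|u|^2w\le3\sum_O\int_O|u_O|^2w+3\sum_B\int_B\big(|u_B^{\rm tr}|^2+|u_B^{\rm tan}|^2\big)w .
$$
Here $B$ runs over $O(R^{4\eta})$ balls $B(z_B,\rho/2)$ with $z_B\in B(z_0,R)$, and the following hold.
\begin{enumerate}
\item[(a)] $\int_Ow\le CD^{-m}\|w\|_1$ with $C$ absolute, and $\sum_O\|u_O\|^2\le(D+1)\|u\|^2$.
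\item[(b)] $\sum_B\|u_B^{\rm tr}\|^2\le C_D\|u\|^2$.
\item[(c)] Each tube of $u_B^{\rm tan}$ satisfies $|\bv_T\cdot\nabla d(z)|\le W/(2\rho)$ for $z\in\Omega_d$ with $r_T(z)\le20W$ and $|t-t_B|\le10\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{GK} to $w$ if $m=4$, and to the integral of $w$ in the chosen coordinate if $m=3$. Regard the polynomial as a function on $\R^4$, and let $d$ be the distance to its zero set. Let the sets $O$ be the parts of the partition, intersected with $\{d>2W\}$. Let $u_O$ consist of the tubes that pass through a point of $O$. The axis of such a tube enters the corresponding part, which gives (a).

Cover $B(z_0,R)$ by balls $B$ with bounded overlap. For each $B$, consider the tubes that pass through a point of $B\cap\{d\le2W\}$. Call a time $t$ \emph{exceptional} for $T$ in either of two cases:
\begin{itemize}
\item $t$ is a boundary point of $\{t:d(x_T(t),t)\le3W\}$;
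\item some $z=(x,t)\in\Omega_d$ has $r_T(z)\le20W$, $d(z)\le30W$ and $|\bv_T\cdot\nabla d(z)|>W/(2\rho)$.
\end{itemize}
By Lemma \ref{trans}, the exceptional times lie in $O_D(1)$ intervals of length $O_D(\rho)$.

Put $T$ in $u_B^{\rm tr}$ if $[t_B-10\rho,t_B+10\rho]$ contains an exceptional time, and in $u_B^{\rm tan}$ otherwise. During a time interval of length $\rho$, a tube meets $O(1)$ balls. This gives (b). For a tube of $u_B^{\rm tan}$, we have $d\le3W$ on its axis throughout $|t-t_B|\le10\rho$. Hence $d\le23W$ where $r_T\le20W$, and (c) follows.
\end{proof}

\subsection{Equidistribution}
A tangent wave is essentially constant at scale $R^{1/2}$ in directions that cross the level sets of $d$. We use this to spread out the weight.

\begin{lemma}\label{equi}
Let $u$ be $\delta$-tangent to a distance function $d$. Let $w$ be supported in $B(z',\rho/2)$, with $z'\in B(z_0,R)$. There is a weight $\tilde w$ supported in $B(z',\rho)$ such that $[\tilde w]\les[w]$,
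$$
\int|u|^2w\les R^{C\delta}\int|u|^2\tilde w,\qquad\text{and}\qquad\int_{\{d\in J\}}\tilde w\les|J|\,R^{-1/2}\|w\|_1\quad\text{for every interval }J .
$$
\end{lemma}

\begin{proof}
Let $Q$ run over the cubes of a grid of side $W/10$ that meet the support of $w$. Let $u_Q$ consist of the tubes passing through some point of $2Q$. On $2Q$, the difference $u-u_Q$ is negligible. We discard $Q$ if $u_Q$ has no tubes.

Let $\mathcal N=\nabla d(\Omega_d\cap2Q)$. For $\bn=(n_x,n_t)\in\mathcal N$, put $\bn^*=(n_x,-\kappa^2n_t)$. Every tube of $u_Q$ satisfies $|\bv_T\cdot\bn|\le W/R$. By \eqref{vel}, this has two consequences. First, $|n_x|\ges1$ and
$$
\bn\cdot\bn^*=|n_x|^2-\kappa^2n_t^2\ge c_0
$$
for an absolute $c_0>0$. Second, the identity
$$
(1+\kappa^2\phi(\xi))\,(v(\xi),1)\cdot\bn=n_t-\bn^*\cdot(\xi,\phi(\xi))
$$
shows that the restriction of $u_Q$ to any line with direction $\bn^*$ has its spectrum in an interval of length $O(R^{-1/2+\delta})$. Hence, up to a negligible error,
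\begin{equation}\label{band}
|u_Q(z)|^2\les R^{-1/2+\delta}\int_{|s|\le R^{1/2}}|u_Q(z+s\bn^*)|^2\,ds\qquad\text{for all }z .
\end{equation}

Choose a $c_0/2$-net $\{\bn_l\}$ in $\mathcal N$, with an absolutely bounded number of elements. Let $\pi_{Q}$ be the convolution of the uniform probability measures on the segments $\{s\bn_l^*:|s|\le R^{1/2}\}$. Set
$$
\tilde w=\sum_Q(w\one_Q)*\pi_Q .
$$
Each term is supported in $2Q$. Applying \eqref{band} once for each $l$ gives the bound for $\int|u|^2w$. A ball of radius $r\le W$ meets $O(1)$ terms, each of which is an average of translates of $w\one_Q$. For $r>W$ we have $\int_{B(z,r)}\tilde w\le\int_{B(z,2r)}w$. Thus $[\tilde w]\les[w]$.

Up to a null set, $2Q\cap\{d\in J\}$ is the union of the sets
$$
Y_l=\{z\in\Omega_d\cap2Q:\ d(z)\in J,\ |\nabla d(z)-\bn_l|\le c_0/2\}.
$$
On $Y_l$ we have $\bn_l^*\cdot\nabla d\ge c_0/2$. A line with direction $\bn_l^*$ meets $Y_l$ in a bounded number of intervals (Appendix \ref{app:dist}), so their total length is $O(|J|)$. Performing the $l$-th convolution last, we find that $(w\one_Q)*\pi_Q$ has mass $O(|J|R^{-1/2})\int_Qw$ on $Y_l$. It remains to sum over $l$ and $Q$.
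\end{proof}

\subsection{Tangent waves}
We can now prove the first bound in \eqref{two}.

\begin{proposition}\label{tan}
For each $\eps>0$ there is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$. Let $u$ be a wave at scale $R$ that is $\delta$-tangent to a distance function $d$ of degree $D_1$, and let $w$ be supported in $B(z_0,R)$. Then
$$
\int|u|^2w\le C(\eps,\delta,D_1)\,R^{-1/6+\eps}\,\|w\|_1^{1/3}[w]^{2/3}\|u\|^2 .
$$
\end{proposition}

\begin{proof}
By homogeneity and \eqref{triv}, after renaming $\eps\le1/100$, it suffices to show that
\begin{equation}\label{indtan}
\int|u|^2w\le\bC X,\qquad X=R^{-1/6+2\eps}\|w\|_1^{1/3+\eps}\|u\|^2,\qquad\text{whenever }[w]\le1 .
\end{equation}
We choose $D$ large and $\eta$ small in terms of $\eps$, then $\delta_0$ small in terms of $\eps\eta$, then $R_0$ large, and finally $\bC$ large.

The trivial bound $\int|u|^2w\les\|w\|_1\|u\|^2$ proves \eqref{indtan} if $R\le R_0$ or $\|w\|_1\le1/R$. By induction, we may therefore assume \eqref{indtan} at all scales up to $R/2$, and at scale $R$ for weights of mass at most $\|w\|_1/2$. We may also assume that $\|w\|_1>1/R$.

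After removing a null set, split $w$ into four weights, the $a$-th of which is carried by $\Omega_d\cap\{|\partial_ad|\ge1/2\}$. To the $a$-th weight apply Lemma \ref{part} with $m=3$ and the $a$-th coordinate. Call the new distance function $d'$, so that $\partial_ad'=0$.

\smallskip\noindent\textbf{I. The sets $O$.}
Subwaves remain tangent to $d$. By the induction on the mass, these terms contribute at most
$$
12(D+1)(CD^{-3})^{1/3+\eps}\,\bC X\le\tfrac14\bC X .
$$

\smallskip\noindent\textbf{II. Transverse terms.}
Apply Lemma \ref{equi} to $u_B^{\rm tr}$ and $w\one_B$, obtaining $\tilde w$. Then use Lemma \ref{rescale} to write $u_B^{\rm tr}$ as a wave $u'$ at scale $\rho$ with center $z_B$. Put $W'=\rho^{1/2+\delta}$. For large $R$,
$$
10W'+2W\le10W,\qquad W/R+C\rho^{-1/2}\le W'/\rho .
$$
Hence $u'$ is $\delta$-tangent to $d$ at scale $\rho$.

Integrate \eqref{tangent} along almost every line parallel to $\bv_{T'}$ and use the continuity of $d$. This shows that $d$ varies by $O(W')$ on $\{r_{T'}\le W',\ |t-t_B|\le\rho\}$. So each tube of $u'$ meets $O(1)$ of the layers
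$$
B(z_B,\rho)\cap\{lW'\le d<(l+1)W'\},\qquad l=0,1,2,\dots
$$
By Lemma \ref{equi}, the mass of $\tilde w$ in a layer is $\les R^\delta(\rho/R)^{1/2}\|w\|_1$. In each layer, apply \eqref{indtan} at scale $\rho$ to the tubes that meet it, after dividing $\tilde w$ by a constant. Summing over the layers and using Lemma \ref{part}(b), we get a total of
$$
\les\bC R^{C\delta}\rho^{-1/6+2\eps}\big((\rho/R)^{1/2}\|w\|_1\big)^{1/3+\eps}\|u\|^2\le R^{C\delta-2\eps\eta}\,\bC X .
$$
This contribution is at most $\frac14\bC X$ if $C\delta_0\le\eps\eta$ and $R_0$ is large.

\smallskip\noindent\textbf{III. Tangent terms.}
Let $z\in B\cap\Omega_d\cap\Omega_{d'}$ with $|\partial_ad(z)|\ge1/2$. The unit vectors $\nabla d(z)$ and $\nabla d'(z)$ are uniformly independent. For a tube of $u_B^{\rm tan}$ passing through $z$, the product of $\bv_T$ with each of them is $O(W/\rho)$. So these vectors $\bv_T=(v_T,1)$ lie within $O(W/\rho)$ of a two-dimensional subspace. Consequently, the velocities $v_T$ lie within $O(W/\rho)\le R^{-1/2+3\eta}$ of a line.

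Now apply \eqref{flat2} with $3\eta$ in place of $\eta$, and sum over the $O(R^{4\eta})$ balls. The result is
$$
\les R^{-1/6+C\eta}\|w\|_1^{1/3}\|u\|^2\le X,
$$
provided that $C\eta\le\eps$; here we used $\|w\|_1>1/R$. The implicit constant does not depend on $\bC$, and the same is true of the negligible errors. Taking $\bC$ large closes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{weighted}}\label{sec:top}
By homogeneity, it suffices to prove the following for every wave $u$ at scale $R$ and every $w$ supported in $B(z_0,R)$ with $[w]\le1$:
\begin{equation}\label{indtop}
\int|u|^2w\le\bC X,\qquad X=R^\eps\|w\|_1^{4/15}\|w\|_\infty^{1/15}\|u\|^2 .
\end{equation}
By \eqref{triv}, the trivial bound is $\les\|w\|_1^{2/3}R^{4/15}X$. This settles the cases $R\le R_0$ and $\|w\|_1\le1/R$. We use the same double induction as before. Apply Lemma \ref{part} with $m=4$, with a large absolute $D$, and with $\delta=\eta$ small in terms of $\eps$.

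\smallskip\noindent\textbf{I. The sets $O$.}
Since $4\cdot\frac4{15}>1$, these terms contribute at most
$$
3(D+1)(CD^{-4})^{4/15}\,\bC X\le\tfrac14\bC X .
$$

\smallskip\noindent\textbf{II. Transverse terms.}
By Lemma \ref{rescale}, Lemma \ref{part}(b) and \eqref{indtop} at scale $\rho$, they contribute at most $CC_D(\rho/R)^\eps\bC X$. This is at most $\frac14\bC X$ for $R\ge R_0$.

\smallskip\noindent\textbf{III. Tangent terms.}
Define $\delta'$ by $\rho^{1/2+\delta'}=W$. It is independent of $R$, and $0<\delta'\le2\eta$. By Lemma \ref{rescale} and Lemma \ref{part}(c), $u_B^{\rm tan}$ is a wave at scale $\rho$ that is $\delta'$-tangent to $d$. For small $\eta$, Proposition \ref{tan} gives
$$
\int_B|u_B^{\rm tan}|^2w\les\rho^{-1/6+\eps/2}\|w\|_1^{1/3}\|u\|^2 .
$$
At each $z\in B\cap\Omega_d$, tangency also places the velocities of the tubes through $z$ within $O(\rho^{-1/2+\delta'})$ of a $2$-plane. So \eqref{flat3}, with parameters $\delta'$ and $2\delta'$, gives
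$$
\int_B|u_B^{\rm tan}|^2w\les\rho^{1/4+\eps/2}\|w\|_1^{1/6}\|w\|_\infty^{1/6}\|u\|^2 .
$$
Take the geometric mean of these two bounds with exponents $3/5$ and $2/5$. Since
$$
-\frac35\cdot\frac16+\frac25\cdot\frac14=0,\qquad\frac35\cdot\frac13+\frac25\cdot\frac16=\frac4{15},\qquad\frac25\cdot\frac16=\frac1{15},
$$
the sum over $B$ is $\les R^{4\eta-\eps/2}X\le X$. The implicit constant is independent of $\bC$, so the induction closes.\qed

\section{Reversed Strichartz estimates}\label{sec:rev}

\subsection{Unit frequency}
For a unit vector $e\in\R^4$, let $L^q_{e^\perp}L^p_e$ be the mixed norm in which one integrates first along lines parallel to $e$. We need general $e$ in order to use Lorentz transformations.

\begin{lemma}\label{unit}
Let $q>30/11$ and $30<p\le\infty$. If $f$ is supported in $B(0,1)$, then
$$
\|Ef\|_{L^q_{e^\perp}L^p_e}\les\|f\|_2,
$$
uniformly in $e$ and $\kappa$.
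\end{lemma}

\begin{proof}
Let $\|f\|_2=1$. Use a grid of unit cubes with one axis parallel to $e$. Let $Y$ be a union of $N$ cubes, with at most $\ell$ in each column parallel to $e$. Then $[\one_Y]\les\ell$. We first show that
\begin{equation}\label{sets}
\int_Y|Ef|^2\les N^{4/15+\eps}\ell^{2/3}.
\end{equation}

Join two cubes of $Y$ if their distance is at most $N$. The connected components $Y_a$ have diameter $O(N^2)$, and their mutual distances exceed $N$. Let $\psi\in C_c^\infty(B(0,2))$ be real and equal to $1$ on $B(0,1)$. By stationary phase, the kernel of $E\psi^2E^*$ is $O(\langle z-z'\rangle^{-3/2})$. By Schur's test, the part of $\one_YE\psi^2E^*\one_Y$ that connects different components has norm $O(N^{-1/2})$. The remaining part is block diagonal, and Theorem \ref{weighted} applies to each $Y_a$ with $R\sim N^2$. This proves \eqref{sets}.

Let $b_Q=\sup_Q|Ef|\les1$. The spectrum of $Ef$ is bounded, so
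$$
b_Q^2\les\int\langle y\rangle^{-10}\int_Q|Ef(z+y)|^2\,dz\,dy .
$$
Estimate \eqref{sets} is translation invariant, so it also bounds $\sum_{Q\subset Y}b_Q^2$. In particular, for each $h>0$ only finitely many cubes have $b_Q\ge h$.

For dyadic $h\les1$ and $\ell\ge1$, let $J$ be the number of columns in which the number of cubes with $h\le b_Q<2h$ lies in $[\ell,2\ell)$. If $J\neq0$, then
$$
h^2J\ell\les(J\ell)^{4/15+\eps}\ell^{2/3},\qquad\text{so}\qquad h\les J^{-11/30+\eps}\ell^{-1/30+\eps}.
$$
These cubes contribute $O(hJ^{1/q}\ell^{1/p})$ to the mixed norm. Since $1/q<11/30$ and $1/p<1/30$, this is $O(h^\theta\ell^{-\theta})$ for some $\theta>0$, provided that $\eps$ is small. We conclude by summing over $h$ and $\ell$.
\end{proof}

\subsection{The free equations}\label{sec:free}

\begin{lemma}\label{dyadic}
Let $(q,p)$ be admissible, and let $\hat f$ be supported in $\lambda/2\le|\xi|\le\lambda$. Then
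$$
\|e^{it\Delta}f\|_{L^q_xL^p_t}\les\lambda^\gamma\|f\|_2,\qquad
\|e^{it\sqrt{-\Delta+1}}f\|_{L^q_xL^p_t}\les
\begin{cases}\lambda^\gamma\|f\|_2,&\lambda\le1,\\ \lambda^{15/8}\|f\|_2,&\lambda\ge1.\end{cases}
$$
\end{lemma}

\begin{proof}
\noindent\textbf{I. Case $q>30/11$, $p>30$.}
For the Schr\"odinger flow, rescale and use Lemma \ref{unit} with $\kappa=0$. For the Klein--Gordon flow with $\lambda\le1$, use the same lemma and the identity
\begin{equation}\label{scale}
e^{it\sqrt{-\Delta+1}}f(x)=c\,e^{it}\lambda^3E_\lambda[\hat f(\lambda\,\cdot)](\lambda x,\lambda^2t).
\end{equation}

Now let $\lambda\ge1$. The part of the hyperboloid $\{(\xi,\langle\xi\rangle)\}$ over the support of $\hat f$ has hyperbolic volume $O(\lambda^2)$. Cut it into $O(\lambda^2)$ disjoint pieces, each of which is mapped into $\{|\xi|\le1\}$ by a boost with Lorentz factor comparable to $\lambda$. Let $f=\sum f_a$ be the corresponding decomposition. The measure $d\xi/\langle\xi\rangle$ is Lorentz invariant, so
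$$
|e^{it\sqrt{-\Delta+1}}f_a(x)|=|E_1g_a(\mathcal L_az)|,\qquad\|g_a\|_2\les\lambda^{1/2}\|f_a\|_2 .
$$
Here $g_a$ is supported in $B(0,1)$, $\det\mathcal L_a=1$, and $\mathcal L_a$ maps the unit time vector to a vector of length comparable to $\lambda$. Let $e$ be the direction of that vector. Lemma \ref{unit} and a change of variables give
$$
\|e^{it\sqrt{-\Delta+1}}f_a\|_{L^q_xL^p_t}\les\lambda^{1/2+1/q-1/p}\|f_a\|_2 .
$$
Summing over $a$ costs a factor $\lambda$, and $\frac32+\frac{11}{30}<\frac{15}8$.

\smallskip\noindent\textbf{II. Case $q\ge4$, $p=2$.}
Write the flow as $e^{it\omega(|\nabla|)}$. Apply Plancherel's theorem in $t$, Minkowski's inequality, and the Stein--Tomas theorem $L^2(S^2)\to L^q(\R^3)$ \cite{Ste} on each sphere $|\xi|=r$. This gives
$$
\|e^{it\omega(|\nabla|)}f\|^2_{L^q_xL^2_t}\les\int\frac{r^{4-6/q}}{|\omega'(r)|}\|\hat f(r\,\cdot)\|^2_{L^2(S^2)}\,dr\sim\frac{\lambda^{2-6/q}}{|\omega'(\lambda)|}\|f\|_2^2,
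$$
which implies all three bounds.

\smallskip
The points $(1/q,1/p)=(11/30,1/30)$ and $(1/4,1/2)$ lie on the line $4/q+1/p=3/2$. Hence every admissible point is a convex combination of points from cases I and II. H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{mainS} and \eqref{mainKG}]
Choose $q_0<q<q_1$ such that both $(q_i,p)$ are admissible, and let $\gamma_0\ne\gamma_1$ be the corresponding regularities. By Lemma \ref{dyadic}, the Schr\"odinger flow maps $\dot B^{\gamma_i}_{2,1}$ to $L^{q_i}_xL^p_t$. So does the part of the Klein--Gordon flow with frequencies $|\xi|\le1$. Real interpolation \cite{BeLo} gives boundedness from $\dot H^\gamma$ to $L^{q,2}_xL^p_t$. Since $15/8<2$, the remaining part of the Klein--Gordon flow maps $\dot H^2$ to both spaces $L^{q_i}_xL^p_t$, and hence to $L^{q,2}_xL^p_t$.
\end{proof}

\subsection{Counterexamples}
For completeness we recall the two known examples, which prove the negative part of Theorem \ref{main}. Either of the two estimates, with $L^q_x$ on the left, implies
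\begin{equation}\label{nec}
\|E_0f\|_{L^q_xL^p_t}\les\|f\|_2\qquad\text{for $f$ supported in }\tfrac12\le|\xi|\le2 .
\end{equation}
For \eqref{mainKG} this follows from \eqref{scale} and Fatou's lemma as $\lambda\to0$, because $\gamma<2$. Below, $c>0$ is a small constant.

\smallskip\noindent\textbf{I. One wave packet.}
Let $f$ be the indicator function of $B(e_1,cR^{-1/2})$. Then $\|f\|_2\sim R^{-3/4}$, and $|E_0f|\ges R^{-3/2}$ for $|x+te_1|\le R^{1/2}$ and $|t|\le R$. So \eqref{nec} requires $R^{2/q+1/(2p)}\les R^{3/4}$, that is, $4/q+1/p\le3/2$.

\smallskip\noindent\textbf{II. The arithmetic example \cite{Bou,DKWZ}.}
By Bernstein's inequality in $t$, we may take $p=\infty$. Let $N$ be a large integer, and let $f$ be the indicator function of $(1,(4\pi N^2)^{-1},0)+\Xi$, where
$$
\Xi=\big\{\zeta:\ |\zeta_1|,|\zeta_3|\le cN^{-3},\ |\zeta_2-k/N|\le cN^{-6}\text{ for some }k=1,\dots,N\big\}.
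$$
Thus $|\Xi|\sim N^{-11}$. At the times $t=4\pi N^2j$, $j\in\Z$, the part of the phase that depends on $\zeta$ is
$$
(x_1+t)\zeta_1+(x_2+j)\zeta_2+x_3\zeta_3+t|\zeta|^2/2 .
$$
It lies in $2\pi\Z+O(c)$ provided that
$$
|x_1|,|x_2|\le N^6,\quad|x_3|\le N^3,\quad|x_1+t|\le100N^3,\quad\dist(x_2+j,2\pi N\Z)\le c .
$$
For each $x_1$, at least $6N$ consecutive values of $j$ are allowed. So a fixed fraction of the values of $x_2$ is covered. Hence $\sup_t|E_0f|\ges|\Xi|$ on a set of measure $\ges N^{15}$. Now \eqref{nec} requires $N^{15/q}\les N^{11/2}$, that is, $q\ge30/11$.

\subsection{The equations with a potential}\label{sec:pot}

\begin{proof}[Proof of Theorem \ref{pot}]
We use the structure formula of Beceanu--Schlag \cite[Theorem 1.1]{BeSch}. Under our hypotheses, the wave operator $W_+$ of $H$ has the form
$$
W_+f(x)=f(x)+\int_{S^2}\int_{\R^3}g(x,dy,\omega)f(S_\omega x-y)\,d\omega,\qquad\int_{S^2}\|g(x,dy,\omega)\|_{\mathcal M_yL^\infty_x}\,d\omega<\infty,
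$$
where $S_\omega$ is the reflection in $\omega^\perp$. Thus $|W_+f|$ is dominated by an integral, against a finite measure, of copies of $|f|$ composed with isometries. By Minkowski's inequality, $W_+$ is bounded on $L^{q,2}_xL^p_t$.

We also have $F(H)P_c=W_+F(-\Delta)W_+^*$ for Borel functions $F$, and $\|W_+^*f\|_{\dot H^s}=\|H^{s/2}P_cf\|_2$. It remains to apply Theorem \ref{main} to $W_+^*f$.
\end{proof}

\appendix

\section{Decoupling, Kakeya and partitioning}\label{app:tools}

\begin{theorem}[Bourgain--Demeter \cite{BoDe}]\label{BD}
Let $j\ge1$ and $p=2(j+2)/j$. Let $\psi$ be a smooth function on a ball of radius $O(1)$ in $\R^j$, with bounded derivatives and with Hessian comparable to the identity. Suppose that the functions $F_a$ on $\R^{j+1}$ have spectra within $O(K^{-2})$ of the parts of the graph of $\psi$ over boundedly overlapping balls of radius $O(K^{-1})$. Then
$$
\Big\|\sum_aF_a\Big\|_p^2\le C_\eps K^\eps\sum_a\|F_a\|_p^2 .
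$$
\end{theorem}

The next consequence is standard; compare \cite{Gu3}. We use the notation of Section \ref{sec:flat}.

\begin{lemma}\label{narrow}
Let $j\in\{1,2\}$ and $p=2(j+2)/j$. Let $\tau$ be a cap of generation $i$, and let $g$ be a set of children whose velocities lie within $C_0\sigma_{i+1}$ of a $j$-plane. For each cell $P$ of $\tau$, up to a negligible error,
$$
\Big\|\sum_{\tau'\in g}u_{\tau'}\Big\|^2_{L^p(P)}\les\Lambda\sum_{\tau'\in g}\|u_{\tau'}\|^2_{L^p(\Lambda P)} .
$$
\end{lemma}

\begin{proof}
Write $\xi=\xi_\tau+\sigma_i\zeta$, where $\xi_\tau$ is the center of $\tau$, and use the variables $(\sigma_i(x-tv_\tau),\sigma_i^2t)$. Then $P$ becomes a cube of side $2K^2$. The phase becomes
$$
\tilde\phi(\zeta)=\sigma_i^{-2}\big(\phi(\xi)-\phi(\xi_\tau)-\sigma_i\nabla\phi(\xi_\tau)\cdot\zeta\big),
$$
which is convex, with Hessian comparable to the identity for $|\zeta|\le K$.

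On the frequency supports in question, $\nabla\tilde\phi$ lies within $O(K^{-1})$ of $b+U$. Here $U$ is a $j$-dimensional subspace, $b\perp U$, and $|b|\les1$. Write $\zeta=\zeta'+\zeta''\in U\oplus U^\perp$ and define
$$
\psi(\zeta')=\min_{\zeta''}\big(\tilde\phi(\zeta)-b\cdot\zeta\big).
$$
This function satisfies the hypotheses of Theorem \ref{BD}, since its Hessian is a Schur complement of the Hessian of $\tilde\phi$. On the frequency supports, $\zeta''$ is within $O(K^{-1})$ of the minimizer. Therefore $\tilde\phi(\zeta)-b\cdot\zeta=\psi(\zeta')+O(K^{-2})$ there, and the projections of the supports to $U$ have bounded overlap.

Multiply by a Schwartz function adapted to $P$, with spectrum in $B(0,K^{-2})$. Apply Theorem \ref{BD}, with $\eps=\eta$, on each translate of the subspace $\{(y-tb,t):y\in U,\ t\in\R\}$. Then integrate over the translates and use Minkowski's inequality. The contribution from outside $\Lambda P$ is negligible.
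\end{proof}

\begin{theorem}[Guth \cite{Gu1}, Bourgain--Guth \cite{BoGu}, Carbery--Valdimarsson \cite{CaVa}]\label{CV}
Let $2\le m\le4$. Consider unit neighborhoods $T$ of lines in $\R^4$, with unit directions $e_T$ and coefficients $a_T\ge0$. Then
$$
\int_{\R^4}\Big(\sum_{T_1,\dots,T_m}a_{T_1}\one_{T_1}\cdots a_{T_m}\one_{T_m}\,|e_{T_1}\wedge\dots\wedge e_{T_m}|\Big)^{\frac1{m-1}}\les\Big(\sum_Ta_T\Big)^{\frac m{m-1}} .
$$
\end{theorem}

\begin{theorem}[Guth--Katz \cite{GuKa}, Guth \cite{Gu2}]\label{GK}
Let $0\le w\in L^1(\R^m)$ and $D\ge1$. There is a nonzero polynomial of degree at most $D$ such that the complement of its zero set is a disjoint union of open sets, each carrying mass at most $C_mD^{-m}\|w\|_1$. Any line meets at most $D+1$ of these sets.
\end{theorem}

\section{Distance functions}\label{app:dist}

We use four basic facts about semialgebraic families; see \cite{Dri}.
\begin{enumerate}
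\item Sets defined from them by first-order formulas again form semialgebraic families.
\item The subsets of $\R$ in such a family are unions of a uniformly bounded number of intervals, some of which may be points.
\item One can select a point from each nonempty set of a family in a semialgebraic way.
\item A semialgebraic function is $C^1$ outside a closed semialgebraic null set. In one variable it is $C^1$ and monotone on each of finitely many intervals, whose number is uniformly bounded in a family.
\end{enumerate}

The distance functions of degree $D$ form a single family, parametrized by the coefficients of the polynomial. Let $\Omega_d$ be the set of points where $d>0$ and near which $d$ is $C^1$. Its complement is null, and $|\nabla d|=1$ on $\Omega_d$. Facts (1) and (2) justify the counts of intervals in Lemmas \ref{part} and \ref{equi}. The following is a version, for distance functions, of the transversality lemma in \cite{Gu3}.

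\begin{lemma}\label{trans}
Let $d$ be a distance function of degree $D$, let $T$ be a tube, and let $\alpha>0$. Consider the set of times $t$ for which some $z=(x,t)\in\Omega_d$ satisfies
$$
r_T(z)\le20W,\qquad d(z)\le30W,\qquad|\bv_T\cdot\nabla d(z)|>\alpha .
$$
This set is a union of $O_D(1)$ intervals of length $O(W/\alpha)$.
\end{lemma}

\begin{proof}
Select such a point $z(t)=(x_T(t)+y(t),t)$ semialgebraically. The set of times splits into $O_D(1)$ points and open intervals $J$, on which $d(z(t))$ and the coordinates of $y(t)$ are $C^1$ and monotone. All these functions are $O(W)$. On each $J$,
$$
\frac{d}{dt}\,d(z(t))=\bv_T\cdot\nabla d+y'\cdot\nabla_xd .
$$
Hence $\alpha|J|\le\int_J\big|\frac d{dt}d(z(t))\big|\,dt+\int_J|y'|\,dt\les W$.
\end{proof}

\end{document}
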